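\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Kawamata's theorem in positive characteristic]{On Kawamata's theorem and good minimal models in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that a projective strongly $F$-regular pair in characteristic $p>0$ has a good minimal model if and only if its log canonical divisor is abundant. There is no restriction on the dimension or on $p$. We deduce Kawamata's semi-ampleness theorem for such pairs, and the finite generation of the canonical ring of every smooth projective fourfold. The proof does not use a canonical bundle formula.
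\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to free Kawamata's theorem on nef and abundant divisors from Hodge theory, and to prove it in positive characteristic. Our main theorem is stronger, since it does not require the divisor to be nef.

A $\Q$-Cartier divisor $D$ on a normal projective variety $X$ is called {\em abundant} if $\kappa(X,D)\geq 0$ and
$$
h^0(X,\lfloor jD\rfloor+G)=O(j^{\kappa(X,D)})
$$
for every divisor $G$. For nef $D$, Fujita's vanishing theorem shows that this is the usual condition $\kappa(X,D)=\nu(X,D)$.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective pair over an algebraically closed field of characteristic $p>0$ which is strongly $F$-regular, or is klt and has a log resolution. Let $D$ be a $\Q$-Cartier divisor on $X$ such that
\begin{itemize}
\item[(a)] $D-(K_X+\Delta)$ is nef, and
\item[(b)] $D$ is abundant.
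\end{itemize}
Then $D$ has a good minimal model. In particular, the ring $\bigoplus_{j\geq0}H^0(X,\lfloor jD\rfloor)$ is finitely generated, and $D$ is semi-ample if it is nef.
\end{thm}

Good minimal models are recalled in Definition \ref{gmm}; we do not require them to be $\Q$-factorial. A divisor with a good minimal model is abundant. So $(X,\Delta)$ has a good minimal model if and only if $K_X+\Delta$ is abundant. Here are two further consequences.

\begin{thm}[Kawamata's theorem]\label{kaw}
Let $(X,\Delta)$ be as in Theorem \ref{main} and let $H$ be a nef $\Q$-Cartier divisor. Suppose that $M=H-(K_X+\Delta)$ is nef and abundant. Suppose also that, for some rational $a>1$, the divisor $M'=aH-(K_X+\Delta)$ satisfies $\kappa(X,M')\geq0$ and $\nu(X,M')=\nu(X,M)$. Then $H$ is semi-ample.
\end{thm}

\begin{cor}\label{four}
Let $(X,\Delta)$ be as in Theorem \ref{main}, for example a smooth projective variety with $\Delta=0$.
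\begin{itemize}
\item[(1)] If $\kappa(X,K_X+\Delta)\geq\dim X-2$, then $(X,\Delta)$ has a good minimal model.
\item[(2)] If $\dim X\leq4$, then the log canonical ring of $(X,\Delta)$ is finitely generated.
\end{itemize}
\end{cor}

In characteristic zero, Theorem \ref{kaw} is due to Kawamata \cite{kawamata}. Fujino \cite{fujino} avoided a gap in the original argument by using Ambro's canonical bundle formula \cite{ambro} to pass to a big divisor on the base of the Iitaka fibration. Finite generation is reduced to \cite{bchm} in the same way \cite{fm}. The passage from abundant divisors to good minimal models is due to Lai \cite{lai} and Gongyo--Lehmann \cite{gl}. A proof of the whole abundance conjecture in characteristic zero has recently been announced \cite{openai}; we do not use it.

In characteristic $p$, the general fiber of the Iitaka fibration can be very singular, and the canonical bundle formula is not available in general (see \cite{witaszek}). For threefolds with $p>5$, the minimal model program was established in \cite{hx,birkar,bw} and finite generation in \cite{waldron}. See \cite{bwx} for recent work on abundance for threefolds. In arbitrary dimension, the closest work is Keel's criterion \cite{keel} and a theorem of Cascini--Tanaka--Xu \cite{ctx}: if $(X,\Delta)$ is strongly $F$-regular, $A$ is ample, and $K_X+\Delta+A$ is strictly nef, then $K_X+\Delta+A$ is ample. The main point of Theorem \ref{main} is that none of $D$, $\Delta$, and $D-(K_X+\Delta)$ is assumed to be big. We never construct a boundary on the base of the Iitaka fibration. Instead, we prove one numerical inequality on $X$ and derive from it everything that we need to know about the base.

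The paper is organized as follows. Section \ref{sec-trace} reviews the trace map of Frobenius, and Section \ref{sec-ineq} proves the inequality just mentioned. In Section \ref{sec-zar}, we use it to construct a rational Zariski decomposition of $D$. In Section \ref{sec-fg}, we use it again to show that the positive part is semi-ample. The results stated above are proved in Section \ref{sec-main}. Section \ref{sec-app} is an appendix on a semi-ampleness criterion needed in Section \ref{sec-fg}. In Section \ref{sec-com}, we comment on the sources of the method and on what remains open.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$. A pair $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. Points are closed, and curves are irreducible and projective. A {\em smooth alteration} is a generically \'etale alteration by a smooth projective variety. By \cite{dejong}, it exists and can be chosen so that a given divisor pulls back to one with simple normal crossing support. We often omit pull-backs from the notation.

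\section{Quick review of the trace map}\label{sec-trace}

\begin{say}
For a $\Q$-divisor $M$ on a normal projective variety $V$, we put
$$
\Gamma(M)=\{f\in k(V)^\times ;\ \dv f+M\geq0\}\cup\{0\}.
$$
Products of subspaces of $k(V)$ mean linear spans of products. Valuations are real-valued and trivial on $k$. Positive multiples of divisorial valuations are also called divisorial.

Let $w$ be a valuation of a field containing $k(V)$. For a finite-dimensional subspace $W\subset k(V)$, we put $w(W)=\min_{f\in W}w(f)$. If $M$ is $\Q$-Cartier, then $w(M)$ is the value of a local equation of $M$ at the center of $w$. If moreover $\kappa(V,M)\geq0$, we put
$$
\sigma_w(M)=\inf_{j\geq1}\frac{w(\Gamma(jM))}{j}.
$$
This is convex and homogeneous in $M$. We have $\sigma_w(M)\geq-w(M)$, with equality when $M$ is nef and big.
\end{say}

\begin{say}
Fix a separating transcendence basis $t_1,\dots,t_n$ of $k(V)$. Put $\omega=d\log t_1\wedge\dots\wedge d\log t_n$ and $K_V=\dv\omega$. Every $f\in k(V)$ has a unique expression
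$$
f=\sum_{0\leq\alpha_i<q}f_\alpha^{\,q}\,t^\alpha,\qquad f_\alpha\in k(V).
$$
Put $\phi^e(f)=f_0$. Then $f_\alpha=\phi^e(t^{-\alpha}f)$, and $f\omega\mapsto\phi^e(f)\omega$ is the $e$-th iterate of the Cartier operator.
\end{say}

\begin{lem}\label{roots}
The following hold.
\begin{itemize}
\item[(1)] If $M,M'$ are integral divisors with $M'\leq qM+(1-q)K_V$, then $\phi^e(\OO_V(M'))\subset\OO_V(M)$.
\item[(2)] There is an effective Cartier divisor $G_0\geq\pm K_V$, independent of $q$, such that $t^{\alpha}\in\Gamma(qG_0)$, and such that $f\in\Gamma(qM)$ implies $f_\alpha\in\Gamma(M+G_0)$ for every integral divisor $M$.
\item[(3)] For a smooth alteration $V'\to V$, there is a constant $C$ such that $\ord_y f_\alpha\geq\frac1q\ord_yf-C$ for all $f$, $q$, $\alpha$, and $y\in V'$.
\end{itemize}
\end{lem}

\begin{proof}
In local coordinates $z$, the iterated Cartier operator sends $z^\beta d\log z$ to $z^{\beta/q}d\log z$ if $q$ divides $\beta$, and to zero otherwise. So it sends a form of order $a$ to a form of order at least $(a+m)/q-m$. Here $m=1$ for the order along a prime divisor, and $m=n$ for the order at a point of $V'$. This holds for rational forms too, since we can clear denominators by $q$-th powers. The case $m=1$ gives (1), and (2) follows from (1). The case $m=n$ gives (3), because $\ord_y\omega$ and $\ord_yt_i$ are bounded on $V'$.
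\end{proof}

\begin{say}\label{freg}
A pair $(X,\Delta)$ is {\em strongly $F$-regular} if, for every effective divisor $G$,
$$
\phi^e\bigl(\OO_X((1-q)K_X-\lceil q\Delta\rceil-G)\bigr)=\OO_X\quad\text{for all }e\gg0
$$
(see \cite{hw,ss}). Such a pair is klt. It remains strongly $F$-regular after we add a small multiple of an effective Cartier divisor to $\Delta$, or enlarge $k$. A log smooth klt pair is strongly $F$-regular.
\end{say}

\begin{say}
Let $G$ be an effective Cartier divisor on $X$. Let $P_X(G)$ be the $\mathbb P^1$-bundle associated to $\OO_X\oplus\OO_X(G)$. Its function field is $k(X)(T)$, and it has disjoint sections $S_0,S_\infty$ with $\dv T=S_0-S_\infty+G$. For a Cartier divisor $M$ on $X$, we have
\begin{equation}\label{secbundle}
\Gamma(M+iS_\infty)=\bigoplus_{j=0}^i\Gamma(M+jG)\,T^j .
\end{equation}
If $G$ is nef, then so is $S_\infty$. We put $S=\dv(1+T)+S_\infty$.
\end{say}

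\begin{lem}\label{bundle}
Let $0<\eta\leq1$ and $0\leq\epsilon<1$ be rational. On $\widetilde X=P_X(G)$, put
$\widetilde\Delta=\Delta+(1-\eta)(S_0+S_\infty)+\epsilon S$. Then
$$
K_{\widetilde X}+\widetilde\Delta\sim_\Q K_X+\Delta+\eta G+(\epsilon-2\eta)S_\infty .
$$
If $(X,\Delta+\epsilon G)$ is strongly $F$-regular, then so is $(\widetilde X,\widetilde\Delta)$.
\end{lem}

\begin{proof}
The formula follows from $K_{\widetilde X}\sim K_X-S_0-S_\infty$. Let $g$ be a local equation of $G$. Then $u=g/T$ is a fiber coordinate on $\widetilde X\setminus S_0$, with $S_\infty=(u=0)$ and $S=(u+g=0)$. Let $0\neq h\in\OO_X[u]$ have lowest coefficient $h_0$. For $q\gg0$, the lowest exponent $i$ of
$$
h\,u^{\lceil(1-\eta)q\rceil}(u+g)^{\lceil\epsilon q\rceil}
$$
is less than $q$, and all its exponents are less than $i+q$. Locally there is a $q^{-1}$-linear map $\psi:\OO_X(\lceil q\Delta\rceil)\to\OO_X$ with $\psi(h_0g^{\lceil\epsilon q\rceil})=1$. Send $fu^{i+qj}$ to $\psi(f)u^j$, and send the other monomials to zero. This map takes the displayed element to $1$, which gives the required splitting. Near $S_0$, which is disjoint from $S$, the same argument applies with $\epsilon=0$.
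\end{proof}

We also record an elementary estimate (cf.~\cite{mustata}).

\begin{lem}\label{curve}
Let $C$ be a curve on a smooth projective variety $V$, and let $x\in C$. There is a constant $c$ such that every effective $\Q$-divisor $\Theta$ satisfies
$$
\Theta\cdot C\geq\ord_x\Theta\cdot\mult_xC-c\cdot\ord_C\Theta,
$$
where $\ord_C\Theta=\min_{y\in C}\ord_y\Theta$.
\end{lem}

\begin{proof}
We may assume that $\Theta$ is integral. Put $m=\ord_C\Theta$. On the normalization $\widetilde C$, the $m$-jet of the equation of $\Theta$ is a nonzero section of $\mathrm{Sym}^m\Omega_V\otimes\OO(\Theta)$. Its components are Hasse derivatives of order $m$, so they lie in $\mathfrak m_x^{\ord_x\Theta-m}$. Fix an embedding $\Omega_V|_{\widetilde C}\subset\mathcal L^{\oplus\dim V}$ with $\mathcal L$ invertible. We obtain a nonzero section of $\mathcal L^m\otimes\OO(\Theta)$ with at least $(\ord_x\Theta-m)\mult_xC$ zeros.
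\end{proof}

\section{A Frobenius inequality}\label{sec-ineq}

In Sections \ref{sec-ineq}--\ref{sec-fg}, $(X,\Delta)$ is a projective strongly $F$-regular pair of dimension $n$, $K=k(X)$, and $A$ is an effective very ample divisor on $X$. We call a $\Q$-Cartier divisor $M$ {\em adjoint} if $bM-(K_X+\Delta)$ is nef for some rational $b>0$.

\begin{defn}\label{orderfn}
An {\em order function with defect $\lambda$} consists of functions $\mu_M:\Gamma(M)\to[0,\infty]$, one for each Cartier divisor $M$ on $X$, such that
\begin{itemize}
\item[(1)] each set $\{\mu_M\geq t\}$ is a linear subspace,
\item[(2)] $\mu_{M+M'}(ff')\geq\mu_M(f)+\mu_{M'}(f')$, and
\item[(3)] $\mu_M(\phi^ef)\geq\frac1q\mu_{M'}(f)-\lambda$ whenever $M'\leq qM+(1-q)K_X$.
\end{itemize}
\end{defn}

The next result says that if one linear system with almost minimal base locus has large order, then asymptotically every section has positive order.

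\begin{prop}\label{key}
Let $M$ be a Cartier divisor and $B$ an effective Cartier divisor. Let $b,c>0$ be rational numbers such that $bM-(K_X+\Delta)$ is nef and $(X,\Delta+cB)$ is strongly $F$-regular. Let $\mu$ be an order function with defect $\lambda$. Assume that a subspace $0\neq W\subset\Gamma(M)$ satisfies
\begin{itemize}
\item[(a)] $w(W)\leq\sigma_w(M)+w(B)$ for every divisorial valuation $w$, and
\item[(b)] $\mu_M\geq J$ on $W$.
\end{itemize}
Let $\gamma<(cJ-\lambda)/(c+b)$. Then, for all $l\geq1$, $s\in\Gamma(lM)$, and $\delta>0$, there are integers $m\geq1$ and $0\leq h\leq\delta m$ such that
$$
\mu_{mlM+hA}(s^m)>\gamma ml .
$$
\end{prop}

\begin{proof}
Put $b'=b/c$ and $N=(bM-K_X-\Delta)/c$. Let $\pi:Y\to X$ be the normalized blow-up of the base ideal of $|lM|$. Define $P$ by $\Gamma(lM)\OO_Y=\OO_Y(lP)$. Then $P\leq\pi^*M$ and $w(P)\leq-\sigma_w(M)$, and every positive combination of $P$ and $\pi^*A$ is ample.

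Fix a sufficiently divisible multiple $l_1$ of $l$. Write $W^{l_1}\OO_Y=\mathfrak w\cdot\OO_Y(l_1P)$ with an ideal $\mathfrak w$. By (a), $\OO_Y(-l_1B)$ is contained in the integral closure of $\mathfrak w$. Hence there is $u_0\in l_1\mathbb N$ such that
\begin{equation}\label{integral}
W^u\OO_Y\supset\OO_Y(uP-(u+u_0)B)\qquad\text{for all }u\in l_1\mathbb N.
\end{equation}

Given $q$, let $u$ be the largest multiple of $l_1$ with $u\leq cq$. Since $q-u/c$ is bounded, there are effective Cartier divisors $G,G'$ on $X$, independent of $q$, such that the Cartier divisor
$$
M_0=-\tfrac uc(K_X+\Delta)-G=uN-ub'M-G
$$
satisfies
\begin{gather*}
M_0\leq(1-q)K_X,\\
M_0-(u+u_0)B\geq(1-q)K_X-q(\Delta+cB)-G'.
\end{gather*}
By \ref{freg}, for $q\gg0$ we have
\begin{equation}\label{local}
\phi^e\bigl(\OO_X(M_0-(u+u_0)B)\bigr)=\OO_X .
\end{equation}
By Fujita vanishing and Castelnuovo--Mumford regularity, there is $h_0\geq1$, independent of $q$, such that $h_0A-G+uN$ is free. Put
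\begin{gather*}
M_1=u(1+b')M+h_0A,\qquad H=u(1+b')P+h_0\pi^*A,\\
U=W^u\cdot\Gamma(h_0A-G+uN)\subset\Gamma(M_1+M_0).
\end{gather*}
Then $H$ is an ample Cartier divisor on $Y$, we have $\Gamma(mH)\subset\Gamma(mM_1)$, and $\mu_{M_1+M_0}\geq uJ$ on $U$.

By \eqref{integral} and $P\leq\pi^*M$, we have
$$
U\cdot\OO_Y(-H)\supset\OO_Y(M_0-(u+u_0)B).
$$
Thus, by \eqref{local}, $\phi^e$ maps $F^e_*(U\otimes_k\OO_Y(-H))$ onto a coherent subsheaf of $K$ which contains $\OO_Y$. Twist by $mH$ and apply Serre vanishing to the kernel. We obtain
$$
\Gamma(mH)\subset\phi^e\bigl(U\cdot\Gamma((qm-1)H)\bigr)\qquad\text{for }m\gg0 .
$$
Let $a_m$ be the infimum of $\mu_{mM_1}$ on $\Gamma(mH)$, and put $\beta=uJ-q\lambda$. By Definition \ref{orderfn},
$$
q\,a_m\geq a_{qm-1}+\beta\qquad\text{for }m\gg0.
$$
Equivalently, the quotient
$$
\frac{a_m-\beta/(q-1)}{m-1/(q-1)}
$$
does not increase when $m$ is replaced by $qm-1$.

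Since $H$ is ample, $\Gamma(mH)\Gamma(m'H)=\Gamma((m+m')H)$ for $m,m'\gg0$. So $a_m$ is superadditive in that range. Therefore $\bar a=\lim a_m/m\in[0,\infty]$ exists, and $a_m\leq m\bar a$ for $m\gg0$. By iteration, the displayed quotient is at least $\bar a$. If $\bar a$ is finite, these two inequalities give $\bar a\geq\beta$. So $\bar a\geq\beta$ in every case.

Finally, $s^{mu(1+b')/l}\in\Gamma(mH)$. As $q\to\infty$, we have $h_0/u\to0$ and
$$
\frac{\beta}{u(1+b')}\longrightarrow\frac{cJ-\lambda}{c+b}.
$$
The assertion follows by taking first $q$ and then $m$ large.
\end{proof}

\section{Zariski decomposition of abundant divisors}\label{sec-zar}

Let $D$ be an effective Cartier divisor on $X$. Put $R_j=\Gamma(jD)$, and let $K_0\subset K$ be the field generated by all the $R_j$. Its transcendence degree is $d=\kappa(X,D)$, and each of its elements is a quotient of two elements of some $R_j$. It is algebraically closed in $K$. Indeed, if $a_0f^m+\dots+a_m=0$ with $a_i\in R_j$, then $a_0f\in R_j$ by normality.

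\begin{lem}\label{abund}
The following conditions are equivalent.
\begin{itemize}
\item[(1)] $D$ is abundant.
\item[(2)] For every divisor $G$, the $K_0$-span of $\bigcup_j\Gamma(jD+G)$ is finite-dimensional.
\item[(3)] For every divisor $G$, there are $e_1,\dots,e_\rho\in K$ and $j_0\geq0$ such that $\Gamma(jD+G)\subset\sum_ie_iR_{j+j_0}$ for all $j\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\dim R_j$ grows like $j^d$, (3) implies (1). If $\Gamma(j_1D+G)$ contains $\rho$ elements independent over $K_0$, then $h^0((j+j_1)D+G)\geq\rho\dim R_j$. So (1) implies (2).

Assume (2). Let $V$ be the span, with basis $e_i$ and coordinate functions $c_i:V\to K_0$. Choose an affine open set $U$, disjoint from the supports of $D$ and $G$, such that $\OO(U)$ contains the $e_i$ and a finitely generated $k$-algebra $S_0$ with fraction field $K_0$. By generic freeness, we may assume that $\OO(U)/\sum S_0e_i$ is torsion-free over $S_0$. Then $c_i(f)$ is regular on $U$ for every $f\in\Gamma(jD+G)$.

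Let $E$ be a prime divisor outside $U$ such that $\ord_E$ is nontrivial on $K_0$. We claim that $\ord_Ec_i(f)-\ord_Ef$ is bounded below on $V\setminus\{0\}$. The ring $O=\OO_{X,E}\cap K_0$ is a divisorial valuation ring, hence excellent. So $\widehat K_0/K_0$ is separable. Since $K_0$ is algebraically closed in $K$, the ring $K\otimes_{K_0}\widehat K_0$ is a domain. By Krull's intersection theorem, its noetherian subring $\OO_{X,E}\otimes_O\widehat O$ contains no $\widehat K_0$-line. An $\widehat O$-submodule of a finite-dimensional $\widehat K_0$-space which contains no line is bounded. Applying this to $(V\cap\OO_{X,E})\otimes_O\widehat O$ proves the claim.

Each of the finitely many divisors $E$ above occurs in a member of some $|jD|$, because $\ord_E$ is nontrivial on $K_0$. Choose $0\neq s\in R_{j_0}$ such that $\dv s+j_0D$ contains all of them with large multiplicity. Then $s\,c_i(f)\in R_{j+j_0}$ for $f\in\Gamma(jD+G)$. This gives (3) with the basis $e_i/s$.
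\end{proof}

From now on, $D$ is abundant and adjoint.

\begin{lem}\label{est}
There is a Cartier divisor $B\geq A$ such that, for every valuation $w$ and all integers $j,h\geq0$,
\begin{itemize}
\item[(1)] $w(\Gamma(jD+hA))\geq j\sigma_w(D)-h\,w(B)$, and
\item[(2)] $w(R_j)\leq j\sigma_w(D)+w(B)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\sigma=\sigma_w(D)$, so that $-w(D)\leq\sigma\leq0$. Take $G_0$ from Lemma \ref{roots}, and apply Lemma \ref{abund} (3) to $A+G_0$. Choose an effective Cartier divisor $G_1$ with $e_i\in\Gamma(G_1)$ for all $i$. By Lemma \ref{roots} (2), every $f\in\Gamma(q(jD+A))$ satisfies
\begin{equation}\label{rootest}
\tfrac1q w(f)\geq w(R_{j+j_0})-w(G_0+G_1).
\end{equation}
Take $f\in R_{qj}$ and let $q\to\infty$. We get $w(R_{j+j_0})\leq j\sigma+w(G_0+G_1)$. For $j<j_0$, we have $w(R_j)\leq0$. Thus (2) holds when $B\geq G_0+G_1+j_0D$.

For (1), we may assume $h\geq1$. Let $f\in\Gamma(jD+hA)$ and $j'=\lceil j/h\rceil$. Apply \eqref{rootest} to $f^{\lfloor q/h\rfloor}\in\Gamma(q(j'D+A))$ and let $q\to\infty$. This gives
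$$
w(f)\geq h\bigl((j'+j_0)\sigma-w(G_0+G_1)\bigr).
$$
So $B=A+G_0+G_1+(j_0+1)D$ works.
\end{proof}

Let $\epsilon>0$ be rational. We say that $(\alpha,\beta)\in\mathbb R^2$ {\em supports $w$ at $\epsilon$} if $\sigma_w(D+\epsilon A)=\alpha+\epsilon\beta$ and
$$
w(\Gamma(jD+hA))\geq j\alpha+h\beta\qquad\text{for all }j,h\in\mathbb Z.
$$
Such a pair exists by convexity. We have $\alpha\leq\sigma_w(D)$ and $\beta\leq0$. So Lemma \ref{est} (1) gives
\begin{equation}\label{alpha}
\sigma_w(D)-\epsilon\,w(B)\leq\alpha\leq\sigma_w(D).
\end{equation}

\begin{prop}\label{finite}
There are a finite set $\Sigma\subset K_0^\times$, an integer $r\geq1$, and a rational number $\epsilon_0>0$ with the following property. If $w$ is a valuation of $K$ and $(\alpha,\beta)$ supports $w$ at some $\epsilon\leq\epsilon_0$, then $r\alpha\in w(\Sigma)$, where $w(\Sigma)$ denotes the set of values. In particular, $r\sigma_w(D)\in w(\Sigma)$ for every $w$.
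\end{prop}

\begin{proof}
The last assertion follows from the first and \eqref{alpha}. Choose a rational $c>0$ such that $(X,\Delta+2cB)$ is strongly $F$-regular, and an integer $J>(n+1)/c$.

{\em Step 1.} Let $K'$ be the perfect closure of $K$, and put $\mathcal A=K[T^{\pm1}]\otimes_kK'$. Let $\mathfrak d$ be the kernel of
$$
\ev:\mathcal A\to K',\qquad fT^j\otimes y\mapsto fy.
$$
It is the ideal of a smooth $K'$-point of $X_{K'}\times\mathbb G_m$. We write $\ord$ for the $\mathfrak d$-adic order. Define $\mathfrak d_0\subset K_0[T^{\pm1}]\otimes_kK_0$ in the same way. The quotient by $\mathfrak d_0^J$ is a vector space over the second factor $K_0$, of finite dimension $\ell$. Put $\epsilon_0=1/(\ell+1)$ and $r=\ell!$.

Choose $k$-bases of $R_1,\dots,R_{\ell+1}$, and list their elements as $f_i\in R_{j_i}$. Let $\xi_i$ be the class of $f_iT^{j_i}\otimes1$ modulo $\mathfrak d_0^J$. Call a set $I$ of indices a {\em basis} if $(\xi_i)_{i\in I}$ is a basis of the span of all the $\xi_i$. When we expand the $\xi_\nu$ in all these bases, only finitely many nonzero coefficients $y\in K_0$ occur. Let $\Sigma$ consist of their powers $y^{r/j}$ with $0<|j|\leq\ell$.

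Given $w$ and $(\alpha,\beta)$, choose a basis $I$ which minimizes
$$
w\bigl(\det(\xi_i)_{i\in I}\bigr)-\alpha\sum_{i\in I}j_i ,
$$
where determinants are taken with respect to one fixed basis. Since $|I|\leq\ell$, some $a\in\{1,\dots,\ell+1\}$ differs from $j_i$ for all $i\in I$. For each $\nu$ with $j_\nu=a$, write $\xi_\nu=\sum_{i\in I}y_{\nu i}\xi_i$. By Cramer's rule and minimality,
$$
w(y_{\nu i})+(j_i-a)\alpha\geq0 .
$$
If equality holds once, then $r\alpha\in w(\Sigma)$. So we assume that all these numbers are at least $\theta J$ for some $\theta>0$, and derive a contradiction.

{\em Step 2.} We construct an order function. Extend $w$ to $K'$. For $F\in\mathcal A$, let $\|F\|$ be the maximum of $\min_i(w(y_i)+m_i\alpha)$ over all expressions $F=\sum g_iT^{m_i}\otimes y_i$. The maximum is attained whenever the $g_iT^{m_i}$ are linearly independent over $k$. For a Cartier divisor $M$, put
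$$
\mathcal A_M=\bigoplus_{j\in\mathbb Z}\Gamma(M+jD)T^j\otimes_kK' .
$$
For $f\in\Gamma(M)$, define
$$
\mu_M(f)=\sup\ \min_i\bigl(\theta^{-1}\|F_i\|+\ord F_i\bigr),
$$
where the supremum runs over all finite decompositions $f\otimes1=\sum F_i$ in $\mathcal A_M$. Then $\mu\geq0$, and conditions (1) and (2) of Definition \ref{orderfn} are clear.

Let $\Phi:\mathcal A\to\mathcal A$ be the $q^{-1}$-linear map which sends $gT^j\otimes y$ to $\phi^e(g)T^{j/q}\otimes y^{1/q}$ if $q$ divides $j$, and to zero otherwise. By Lemma \ref{roots} (1), it maps $\mathcal A_{M'}$ into $\mathcal A_M$ when $M'\leq qM+(1-q)K_X$. Clearly $\|\Phi F\|\geq\|F\|/q$. Since $\mathfrak d$ is locally generated by $n+1$ elements, we have $\mathfrak d^m\subset(\mathfrak d^{m'})^{[q]}$ for $m'=\max\{0,\lceil m/q\rceil-n-1\}$. Hence $\ord\Phi F\geq\frac1q\ord F-(n+1)$. So $\mu$ is an order function with defect $n+1$.

For $j_\nu=a$, put $F=\sum_{i\in I}f_iT^{j_i-a}\otimes y_{\nu i}\in\mathcal A_{aD}$. Then $\|F\|\geq\theta J$. The element $f_\nu\otimes1-F$ lies in $\mathfrak d^J$ and satisfies $\|f_\nu\otimes1-F\|\geq0$. Therefore $\mu_{aD}\geq J$ on $R_a$.

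{\em Step 3.} Take an integer $t>0$ with $t\epsilon\in\mathbb Z$. Put $M=ta(D+\epsilon A)$, which is adjoint, and $W=R_a^{\,t}\subset\Gamma(M)$. Then $\mu_M\geq tJ$ on $W$. Since $a\epsilon\leq1$, Lemma \ref{est} gives
$$
w'(W)\leq ta\,\sigma_{w'}(D)+t\,w'(B)\leq\sigma_{w'}(M)+2t\,w'(B)
$$
for every valuation $w'$. Apply Proposition \ref{key} with $2tB$, $c/t$, and $tJ$ in place of $B$, $c$, and $J$. Since $cJ>n+1$, we can take $\gamma>0$.

Let $0\neq s\in\Gamma(lM)$ and $\delta>0$. We obtain $m$, $h\leq\delta m$, and a decomposition $s^m\otimes1=\sum F_i$ in $\mathcal A_{mlM+hA}$ in which each term satisfies either $F_i\in\mathfrak d$ or $\|F_i\|\geq\theta\gamma ml$. Since $(\alpha,\beta)$ supports $w$ at $\epsilon$,
$$
w(\ev F_i)\geq\|F_i\|+ml\,\sigma_w(M)+h\beta .
$$
As $s^m=\sum\ev F_i$, we get $m\,w(s)\geq\theta\gamma ml+ml\,\sigma_w(M)+h\beta$. Letting $\delta\to0$ gives $w(s)/l\geq\sigma_w(M)+\theta\gamma$. This holds for all $l$ and $s$, which contradicts the definition of $\sigma_w(M)$.
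\end{proof}

The next lemma turns this finiteness into a divisor.

\begin{lem}\label{descend}
Let $V$ be a normal projective variety, $r\geq1$ an integer, and $\Sigma\subset k(V)^\times$ a finite set such that every quotient of two of its elements is a morphism $V\to\mathbb P^1$. Let $\tau$ be a homogeneous function on the divisorial valuations of $k(V)$. Assume that there is a smooth alteration $V'\to V$ with the following property:
\begin{itemize}
\item[$(*)$] for each $z'\in V'$ there is $f\in\Sigma$ such that $r\tau(w)=w(f)$ for all divisorial valuations $w$ of $k(V')$ whose center contains $z'$.
\end{itemize}
Then $\tau(w)=-w(L)$ for a $\Q$-Cartier divisor $L$ on $V$. For given $V$, $\Sigma$, and $r$, only finitely many $L$ occur.
\end{lem}

\begin{proof}
Put $L=-\sum_E\tau(\ord_E)E$ on $V$, and define $L'$ on $V'$ in the same way. Since $r\tau(\ord_E)\in\ord_E(\Sigma)$, the sums are finite and there are finitely many possibilities for $L$. By $(*)$, $\tau(w)=-w(L')$.

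Let $F$ be a connected component of the fiber over $z\in V$. For $f\in\Sigma$, let $F_f$ be the open set of points of $F$ near which $rL'=-\dv f$. These sets cover $F$. If $F_f$ meets $F_{f'}$, then $f/f'$ is a unit at $z$, and so $F_f=F_{f'}$. Thus $F=F_f$ for some $f$. By going-down for the finite part of the Stein factorization, every prime divisor through $z$ is the image of a prime divisor which meets $F$. Hence $rL=-\dv f$ near $z$. It follows that $L$ is $\Q$-Cartier and pulls back to $L'$.
\end{proof}

\begin{prop}\label{zariski}
There are a normal projective variety $Z$ with $k(Z)=K_0$ and a nef and big $\Q$-Cartier divisor $L$ on $Z$ such that $R_j=\Gamma(jL)$ for all $j\geq0$.
\end{prop}

\begin{proof}
We may assume $d\geq1$. The number $\sigma_w(D)$ depends only on $w|_{K_0}$, and every valuation of $K_0$ extends to $K$. So we can regard $\tau(w)=\sigma_w(D)$ as a function on the valuations of $K_0$, with $r\tau(w)\in w(\Sigma)$. Choose $Z$ on which the quotients of elements of $\Sigma$ are morphisms to $\mathbb P^1$. Choose a smooth alteration $Z'\to Z$ on which the divisors of the elements of $\Sigma$ are supported in one simple normal crossing divisor $\Xi$.

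Let $z'\in Z'$, and take coordinates at $z'$ adapted to $\Xi$. The monomial valuations with positive weights form an open orthant. On it, $\tau$ is concave: it is the infimum of the functions $w(s)/j$ with $s\in R_j$, and each such $s$ has poles only along $\Xi$, since $\tau(\ord_E)=0$ for $E\not\subset\Xi$. In particular, $\tau$ is continuous there. For $f,f'\in\Sigma$, one of $f/f'$ and $f'/f$ is regular at $z'$. So the linear functions $w(f)$ and $w(f')$ agree everywhere or nowhere on the orthant. By connectedness, a single $f\in\Sigma$ satisfies $r\tau(w)=w(f)$ on the whole orthant.

It follows that $s^r/f^j$ is regular at $z'$ for all $s\in R_j$, and that
$$
\inf_{j,s}\tfrac1j\ord_{z'}(s^r/f^j)=0.
$$
By Izumi's inequality, a divisorial valuation whose center contains $z'$ is bounded on $\OO_{Z',z'}$ by a multiple of $\ord_{z'}$. So $(*)$ holds, and Lemma \ref{descend} gives $L$ with $\sigma_w(D)=-w(L)$ for divisorial $w$.

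This equality shows that $R_j\subset\Gamma(jL)$. The opposite inclusion follows from $\sigma_w(D)\geq-w(D)$, applied to the prime divisors of $X$. Hence $L$ is big. At any given point of $Z'$, the divisors $\frac1j\dv s+L$ with $s\in R_j$ can have arbitrarily small order. So $L$ is nef by Lemma \ref{curve}.
\end{proof}

\section{Proof of the finite generation}\label{sec-fg}

In this section, we prove the following theorem.

\begin{thm}\label{fg}
Let $D$ be an abundant adjoint divisor on a projective strongly $F$-regular pair. Then its section ring is finitely generated. If $D$ is nef, then it is semi-ample.
\end{thm}

We may assume that $k$ is uncountable. Then a constructible set which is covered by countably many constructible sets is covered by finitely many of them.

\begin{defn}\label{equiv}
Let $L$ be a nef divisor on a projective variety $V$. A curve $C$ is {\em $L$-trivial} if $L\cdot C=0$. Two points are {\em $L$-equivalent} if they are equal or are joined by a chain of $L$-trivial curves. We consider two conditions.
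\begin{itemize}
\item[(E1)] $L$-equivalence is a closed subset of $V\times V$.
\item[(E2)] If $L$ is not big on a subvariety $V_1$, then a general point of $V_1$ lies on an $L$-trivial curve in $V_1$.
\end{itemize}
\end{defn}

\begin{prop}\label{classes}
Let $D$ be an effective, abundant, and adjoint Cartier divisor. Let $Z$ be a normal projective variety with $k(Z)=K_0$, and let $L$ be a nef and big Cartier divisor on $Z$ with $\Gamma(jL)=R_j$ for all $j$. Then $L$ satisfies {\em(E1)} and {\em(E2)}.
\end{prop}

\begin{proof}
We may assume $d\geq1$. We have $\sigma_w(D)=-w(L)$ for every $w$. Take smooth alterations $Z'\to Z$ and $Y\to X$ together with a morphism $g:Y\to Z'$ compatible with $K_0\subset K$. On $Y$, the divisor $E=D-L$ is effective. For $x\in Z'$ and $s$ of degree $j$ in $R=\bigoplus R_j$, put
$$
v_x(s)=\ord_x(\dv s+jL).
$$
There is a constant $C_0$ such that, for all $x$, $j$, and $0\neq s\in R_j$,
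\begin{equation}\label{czero}
v_x(R_j)\leq C_0,\qquad v_x(s)\leq C_0j .
\end{equation}
The first bound is Lemma \ref{est} (2) for the order at a point of $g^{-1}(x)$. The second is the usual bound of a multiplicity by a degree. For $c>0$, we define a closed set
$$
F_x(c)=\{z\in Z';\ v_x\leq c\,v_z\text{ on every }R_j\}.
$$

\begin{lem}\label{izumi}
There is a constant $C_1$ such that $z\in F_x(c)$ implies $x\in F_z(C_1c^{d-1})$. Moreover, every curve in $F_x(c)$ is $L$-trivial.
\end{lem}

\begin{proof}[Proof of Lemma \ref{izumi}]
Let $v$ be a divisorial valuation of $K_0$, regarded as an order of vanishing of sections of multiples of $L$. Let $\Omega\subset\mathbb R^d$ be an Okounkov body of $L$ for a flag which starts with the divisor of $v$ (see \cite{lm}). Then $v$ corresponds to a multiple of the first coordinate, whose minimum on $\Omega$ is zero. The valuation vectors of $R_m$ have asymptotic density one in $m\Omega\cap\mathbb Z^d$. So
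$$
\lim_{m\to\infty}m^{-d}\dim\bigl(R_{tm}/\{v\geq um\}\bigr)=\vol\bigl(t\Omega\cap\{v\leq u\}\bigr).
$$
By convexity, the right-hand side is nondecreasing in the real variable $t$. As $t\to\infty$, it tends to $e(v)u^d$ for some $e(v)\in(0,\infty]$. Counting jets at $x$ gives $e(v_x)\leq1/d!$. Taking $t=1/C_0$ and $u=1$ gives $e(v_x)\geq L^d/(d!\,C_0^d)$.

Suppose that $v=v_x/c$ satisfies $v\leq v_z$. Let $0\neq s\in R_j$, $\alpha=v(s)$, and $\beta=v_z(s)$. In $R_{tm}$, we have
$$
\{v_z\geq m\beta\}\supset\{v\geq m\beta\}+s^mR_{(t-j)m}.
$$
Compare codimensions, and let first $m$ and then $t$ tend to infinity. We get
$$
e(v_z)\beta^d\leq e(v)\bigl(\beta^d-(\beta-\alpha)^d\bigr)\leq d\,c^de(v_x)\,\alpha\beta^{d-1}.
$$
This proves the first assertion with $C_1=dC_0^d/L^d$.

Let $C\subset F_x(c)$ be a curve. Then $v=\ord_C$ satisfies $v\geq v_x/c$. So $C\neq Z'$ and $e(v)<\infty$. Let $S$ be the divisor of $v$ on a normal projective model over $Z$, and assume $L\cdot C>0$. Then $L|_S$ is not numerically trivial. On that model, take an ample divisor $A_1$ with sections $a_0,a_1$ of orders $0,1$ along $S$, and a nonzero section $s_0$ of some $t_0L-2A_1$. Let $\mathcal B$ be a maximal set of sections of $m(tL+A_1)$ with independent restrictions to $S$. Every nontrivial linear combination of the sections
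$$
s_0^m\,a_0^{m-i}a_1^i\,b\in R_{(t+t_0)m}\qquad(0\leq i<m,\ b\in\mathcal B)
$$
has order less than $m(1+\ord_Ss_0)$ along $S$. Hence $e(v)$ is at least a fixed positive multiple of $(tL+A_1)^{d-1}\cdot S$. This is unbounded in $t$, a contradiction.
\end{proof}

For positive integers $J$ and $a$, and for $q=p^e$, put
\begin{align*}
W_x^{a,q}&=\{u\in R_{aq};\ v_x(u)\geq Jq\},\\
N_x^{a,q}&=\{z\in Z';\ v_z(W_x^{a,q})\geq q\}.
\end{align*}

\begin{lem}\label{separate}
We can choose $J$, and numbers $\eta_a>0$ depending only on $a$, with the following property. Let $x',y'\in Y$ lie over $x,y\in Z'$, and assume $N_x^{a,q}\cap N_y^{a,q}=\emptyset$. Then $x'$ and $y'$ are not $L$-equivalent, and $L\cdot C\geq\eta_a\mult_{x'}C$ for every curve $C$ through $x'$ and $y'$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{separate}]
Apply Lemma \ref{roots} to $Z$ and $Z'$, with a basis $t_1,\dots,t_d$ of $K_0$, to obtain $G_0$ and a constant $C_2$. Fix $0\neq s_0\in\Gamma(j_0L-G_0)$, and put $a'=a+j_0$. Let $W\subset R_{a'}$ be spanned by the $s_0u_\alpha$ with $u\in W_x^{a,q}\cup W_y^{a,q}$. By Lemma \ref{roots} (3), each of these generators has $v_x\geq J-C_2$ or $v_y\geq J-C_2$.

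Let $z\in Z'$, and let $f$ be a local equation of $L$ at $z$. By assumption, some $u$ as above has $\ord_z(uf^{aq})<q$. Since $\OO_{Z',z}$ is regular, there is a $q^{-1}$-linear endomorphism $\chi$ of $\OO_{Z',z}$ with
$$
1=\chi(uf^{aq})=\sum_\alpha u_\alpha f^a\chi(t^\alpha).
$$
Here $\chi(t^\alpha)$ has poles bounded by $G_0$. It follows that every valuation $w$ satisfies
$$
w(W)\leq-a'w(L)+w(G_0+\dv s_0+j_0L)\leq\sigma_w(a'D)+w(B_1),
$$
where $B_1$ is a fixed effective Cartier divisor on $X$ with $B_1\geq G_0+\dv s_0+j_0L$ on $Y$. Fix rational numbers $b,c>0$ such that $bD-(K_X+\Delta)$ is nef and $(X,\Delta+cB_1)$ is strongly $F$-regular.

For a Cartier divisor $M$ on $X$ and $f\in\Gamma(M)$, put
$$
\mu_M(f)=\sup\ \min_i\ (\ord_{x'}+\ord_{y'})(\dv f_i+M),
$$
where the supremum runs over all finite decompositions $f=\sum f_i$ in $\Gamma(M)$. By Lemma \ref{roots} for $Y\to X$, this is an order function whose defect $\lambda$ does not depend on $x'$ and $y'$. The number $o=\ord_{x'}E+\ord_{y'}E$ is bounded by a constant $o_0$, and $\mu_{a'D}\geq J-C_2+a'o$ on $W$. We choose $J$ so that
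$$
c(J-C_2)-\lambda-b\,o_0>1 .
$$
Apply Proposition \ref{key} to $M=a'D$, with $b/a'$ in place of $b$. Since
$$
\frac{c(J-C_2+a'o)-\lambda}{c+b/a'}=a'o+\frac{c(J-C_2)-\lambda-b\,o}{c+b/a'},
$$
we may take $\gamma=a'(o+\eta_a)$ with $\eta_a=1/(a'(c+b))$.

Let $\delta>0$. Choose $s\in R_{a'l}$ with $\ord_{y'}(\dv s+a'lL)\leq\delta a'l$. We obtain $m$, $h\leq\delta m$, and a decomposition $s^m=\sum f_i$ in $\Gamma(mla'D+hA)$ in which the two orders of each term add up to at least $\gamma ml$. Choose $i$ with $\ord_{y'}f_i\leq\ord_{y'}s^m$. By Lemma \ref{est} (1), the $\Q$-divisor
$$
\Theta=\frac{\dv f_i+mla'L+hB}{mla'}
$$
on $Y$ is effective. As $\delta\to0$, its numerical class tends to $L$, and $\ord_{y'}\Theta\to0$. On the other hand, $\ord_{x'}\Theta+\ord_{y'}\Theta\geq\eta_a$.

Lemma \ref{curve} now gives the inequality for curves through $x'$ and $y'$. Applied successively along a chain of $L$-trivial curves, it shows that the order of $\Theta$ tends to zero at each point $L$-equivalent to $y'$. So $x'$ is not such a point.
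\end{proof}

We return to the proof of Proposition \ref{classes}. Fix $x\in Z'$. We claim that
\begin{equation}\label{NinF}
N_x^{a,q}\subset F_x(2J)\qquad\text{for all large }a\text{ and }q.
\end{equation}
There are finitely many nonzero $s_i\in R_{j_i}$ with $v_x(s_i)>0$ such that each $z\notin F_x(2J)$ satisfies $v_z(s_i)<v_x(s_i)/(2J)$ for some $i$. Put $m_i=\lceil Jq/v_x(s_i)\rceil$. For $a\geq J\max j_i$, we have $s_i^{m_i}R_{aq-m_ij_i}\subset W_x^{a,q}$. By \eqref{czero}, this subspace has order at most $q/2+v_x(s_i)+C_0$ at $z$. This proves \eqref{NinF}.

Put $F_x=F_x(C_1(2J)^d)$. By Lemma \ref{izumi}, if $F_x(2J)$ meets $F_y(2J)$, then $y\in F_x$. So each $y\notin F_x$ satisfies $N_x^{a,q}\cap N_y^{a,q}=\emptyset$ for some $(a,q)$. For fixed $(a,q)$, this is a constructible condition on $y$ by Chevalley's theorem. Hence finitely many $(a,q)$ suffice, and Lemma \ref{separate} applies to all $y\notin F_x$ with a single constant $\eta>0$.

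We prove (E2) on $Y$. Let $V_1\subset Y$ be a subvariety, and let $x'\in V_1$ lie on no $L$-trivial curve in $V_1$. Put $x=g(x')$. By Lemma \ref{izumi}, no curve $C\subset V_1$ through $x'$ is contained in $g^{-1}(F_x)$. Thus $L\cdot C\geq\eta\mult_{x'}C$ for all of them. So the Seshadri constant of $L|_{V_1}$ at $x'$ is positive, and $L|_{V_1}$ is big.

We prove (E1) on $Y$. Define $F_x^i\supset F_x$ in the same way as $F_x$, but using only $R_0,\dots,R_i$. For fixed $i$, these closed sets form a constructible family. After stratifying it into flat families, we see that the set of $x$ for which $L$ is numerically trivial on $F^i_x$ is constructible. For each $x$, we have $F_x^i=F_x$ when $i\gg0$. So a single $i$ makes $L$ numerically trivial on every $F^i_x$. The class of $x'$ lies in $g^{-1}(F_x)$ by Lemma \ref{separate}. It is therefore the connected component of $g^{-1}(F_x^i)$ which contains $x'$. Thus $L$-equivalence is constructible. It is also a countable union of closed sets, because connected $L$-trivial effective $1$-cycles of bounded degree form proper families. Hence it is closed.

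Finally, we descend to $Z$. Condition (E2) descends because every subvariety of $Z$ is the generically finite image of a subvariety of $Y$. Since $Z$ is normal, Stein factorization and going-down show that chains of $L$-trivial curves lift to $Y$. So $L$-equivalence on $Z$ is the image of $L$-equivalence on $Y$, and (E1) descends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
After replacing $D$ by a divisor $\Q$-linearly equivalent to a multiple, we may assume that $D$ is effective and Cartier, and that the divisor $L$ of Proposition \ref{zariski} is Cartier. We show that $L$ is semi-ample. By Propositions \ref{classes} and \ref{criterion}, it is enough to prove that $L$ is torsion on every $L$-equivalence class $F\subset Z$.

Apply Lemma \ref{bundle} with $G=D$, $\epsilon>0$ small, and $\eta=\epsilon/4$. We obtain a strongly $F$-regular pair on $P_X(D)$ for which $\widetilde D=aD+a'S_\infty$ is adjoint for some positive integers $a,a'$. By \eqref{secbundle}, $\widetilde D$ is abundant, of Iitaka dimension $d+1$. On $\widetilde Z=P_Z(L)$, the divisor $\widetilde L=aL+a'S_\infty$ is nef and big, and $\Gamma(j\widetilde L)=\Gamma(j\widetilde D)$. So $\widetilde L$ satisfies (E1) and (E2) by Proposition \ref{classes}.

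Let $P=\widetilde Z\setminus(S_0\cup S_\infty)$ be the $\mathbb G_m$-torsor of $L$. An $\widetilde L$-trivial curve has degree zero on $L$, $S_\infty$, and $S_0$. So it lies in $P$ if it meets $P$. If $C\subset Z$ is $L$-trivial, then $\widetilde L$ is not big on the ruled surface over $C$. By (E2) and the action of $\mathbb G_m$, every point of $P|_C$ lies on an $\widetilde L$-trivial curve which maps onto $C$.

Let $\widetilde F$ be the class of a point of $P|_F$. It is contained in $P$ and maps onto $F$. It is projective by (E1), hence finite over $F$. Since $k^\times$ permutes the classes, the fibers of $\widetilde F\to F$ are the orbits of a finite subgroup of $k^\times$, of order $m$ say. The $m$-th power of the tautological trivialization of $L$ on $\widetilde F$ is therefore constant on these fibers. By Lemma \ref{frobdesc}, $L|_F$ is torsion.

Thus $L$ is semi-ample, and $\bigoplus R_j=\bigoplus\Gamma(jL)$ is finitely generated. If $D$ is nef, then $\sigma_w(D+\epsilon A)=-w(D+\epsilon A)$ for $\epsilon>0$. Lemma \ref{est} (1) then gives $\sigma_w(D)=-w(D)$. So $D$ and $L$ have the same pull-back to the normalized graph of $X\dashrightarrow Z$, and $D$ is semi-ample.
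\end{proof}

\section{Good minimal models and Kawamata's theorem}\label{sec-main}

\begin{defn}[Good minimal model]\label{gmm}
Let $D$ be a $\Q$-Cartier divisor on $X$. A birational map $\varphi:X\dashrightarrow X'$ to a normal projective variety is a {\em good minimal model} of $D$ if
\begin{itemize}
\item[(1)] $\varphi^{-1}$ contracts no divisor,
\item[(2)] $D'=\varphi_*D$ is $\Q$-Cartier and semi-ample, and
\item[(3)] on a normal model with birational morphisms $\pi$ to $X$ and $\pi'$ to $X'$, the divisor $\pi^*D-\pi'^*D'$ is effective and contains the strict transform of every divisor contracted by $\varphi$.
\end{itemize}
When $D=K_X+\Delta$, we speak of a good minimal model of $(X,\Delta)$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $(X,\Delta)$ is strongly $F$-regular. We may assume that $D$ is an effective Cartier divisor which is abundant and adjoint. We use the notation of Section \ref{sec-zar}.

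{\em Step 1.} Let $0<\epsilon'<\epsilon_0$ be rational. Apply Lemma \ref{bundle} with $G=A$, $\epsilon=0$, and $\eta$ small. Then $D+\epsilon'A+(\epsilon_0-\epsilon')S_\infty$ is a big adjoint divisor on $P_X(A)$. By Theorem \ref{fg} and \eqref{secbundle}, the ring
$$
\bigoplus_{\epsilon'j\leq h\leq\epsilon_0j}\Gamma(jD+hA),
$$
with $j$ sufficiently divisible, has finitely many generators $s_i$, of degrees $(j_i,h_i)$. For rational $\epsilon\in[\epsilon',\epsilon_0]$, the number $\sigma_w(D+\epsilon A)$ is the minimum of $\sum x_iw(s_i)$ subject to $x_i\geq0$ and $\sum x_i(j_i,h_i)=(1,\epsilon)$. It is therefore affine in $\epsilon$ between consecutive slopes $h_i/j_i$.

Hence $(0,\epsilon_0]$ is a locally finite union of intervals $I$ with rational endpoints on which
$$
\sigma_w(D+\epsilon A)=\alpha_I(w)+\epsilon\beta_I(w)\qquad\text{for all }w.
$$
By finite generation at the endpoints, $\alpha_I(w)=-w(L_I)$ for a $\Q$-Cartier divisor $L_I$ on some birational model of $X$.

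{\em Step 2.} By convexity, $(\alpha_I(w),\beta_I(w))$ supports $w$ at the rational interior points of $I$. So $r\alpha_I(w)\in w(\Sigma)$ by Proposition \ref{finite}. Fix a normal projective birational model $V$ of $X$ on which the quotients of elements of $\Sigma$ are morphisms to $\mathbb P^1$. Take a smooth alteration of $V$ on which $L_I$ and the divisors of the elements of $\Sigma$ are supported in one simple normal crossing divisor. At each point, a monomial valuation with rationally independent weights shows that locally $rL_I=-\dv f$ for some $f\in\Sigma$.

By Lemma \ref{descend}, only finitely many functions $\alpha_I$ on divisorial valuations occur. By \eqref{alpha}, they converge pointwise to $\sigma_w(D)$ as $I$ approaches $0$. So $\alpha_I(w)=\sigma_w(D)$ for all $I$ close to $0$. By continuity at the endpoints, $\beta_I$ is then also independent of $I$. We conclude that there is a rational $\epsilon_1>0$ such that $\sigma_w(D+\epsilon A)$ is affine on $[0,2\epsilon_1]$ for every divisorial $w$.

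{\em Step 3.} By Theorem \ref{fg} at $\epsilon=0$ and $\epsilon=2\epsilon_1$, there is a projective birational morphism $\pi:Y\to X$ from a normal variety such that
$$
\pi^*(D+\epsilon A)=P_\epsilon+E_\epsilon\qquad(\epsilon\in[0,2\epsilon_1]\cap\Q).
$$
Here $P_\epsilon$ is semi-ample, $E_\epsilon\geq0$, both are affine in $\epsilon$, and $\Gamma(jP_\epsilon)=\Gamma(j(D+\epsilon A))$. Let $\pi':Y\to X'$ be the birational contraction defined by the big divisor $P=P_{\epsilon_1}$. Since $2P=P_0+P_{2\epsilon_1}$, the divisor $P_0$ is the pull-back of a semi-ample divisor on $X'$.

Let $S$ be a prime divisor on $Y$ which is $\pi$-exceptional or occurs in $E_{\epsilon_1}$. Then $\Gamma(jP+S)=\Gamma(jP)$ for all sufficiently divisible $j$. So $\pi'_*\OO_Y(S)=\OO_{X'}$, and $S$ is $\pi'$-exceptional. As $E_0\leq2E_{\epsilon_1}$, we obtain (1) and (2) of Definition \ref{gmm}, with $\pi^*D=\pi'^*D'+E_0$. Suppose that a prime divisor $S\subset X$ does not occur in $E_0$. For sufficiently divisible $j$, some $s\in R_j$ does not vanish along $S$ as a section of $jD$. Then $s\,\Gamma(j\epsilon_1A)\subset\Gamma(jP)$ embeds an open set which meets $S$. So $S$ is not contracted. This proves (3).

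Finally, suppose that $(X,\Delta)$ is klt with a log resolution $\mu:X_1\to X$. Write $K_{X_1}+\Delta_1=\mu^*(K_X+\Delta)+E_1$, where $(X_1,\Delta_1)$ is log smooth and klt, and $E_1\geq0$ is exceptional and contains every exceptional divisor. The divisor $D_1=\mu^*D+E_1$ is abundant and has the same section ring as $D$. Moreover, $D_1-(K_{X_1}+\Delta_1)$ is nef. So $D_1$ has a good minimal model. This model contracts $E_1$, and it is a good minimal model of $D$. The last assertions of the theorem follow from Definition \ref{gmm} and the negativity lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kaw}]
Put $d=\nu(X,M)$, and replace $M$ and $M'$ by $\Q$-linearly equivalent effective divisors. Since $M'-M\sim_\Q(a-1)H$ is nef, we have $\kappa(X,M+M')=\nu(X,M+M')=d$. Flatten the Iitaka fibration of $M+M'$, take a smooth alteration of its base, and normalize the main component. We obtain an alteration $Y\to X$ and an equidimensional morphism $g:Y\to Z$ with $g_*\OO_Y=\OO_Z$, where $Z$ is smooth of dimension $d$.

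Let $A_Z$ be ample on $Z$. Then $m(M+M')-g^*A_Z$ is $\Q$-linearly equivalent to an effective divisor for $m\gg0$. Since $\nu(M+M')=d$, it follows that $M+M'$ is numerically trivial on the generic fiber. So $M$ and $M'$ are vertical. Under these hypotheses on $g$, a $g$-nef divisor which is $\Q$-linearly trivial on the generic fiber is $\Q$-linearly equivalent to a pull-back \cite[Lemma 2.17]{ct}. Thus $H\sim_\Q g^*H_Z$ and $M\sim_\Q g^*M_Z$ on $Y$, with $H_Z$ nef and $M_Z$ nef and big.

Apply Lemma \ref{bundle} with $G=mM$ for sufficiently divisible $m$, with $\eta=1/m$ and $\epsilon=0$. The new pair again satisfies the hypothesis of Theorem \ref{main}, and
$$
K_{\widetilde X}+\widetilde\Delta\sim_\Q H-2\eta S_\infty .
$$
So $\widetilde D=H+S_\infty$ and $\widetilde D-(K_{\widetilde X}+\widetilde\Delta)$ are nef. After the alteration, $\widetilde D$ is the pull-back of a nef and big divisor on a $\mathbb P^1$-bundle over $Z$. Hence $\kappa(\widetilde D)=\nu(\widetilde D)=d+1$. By Theorem \ref{main}, $\widetilde D$ is semi-ample, and so is $H=\widetilde D|_{S_0}$.
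\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
We may assume that $K_X+\Delta\sim_\Q D/m$ for an effective Cartier divisor $D$. Let $K_0$ be as in Section \ref{sec-zar}.

(1) Take a birational morphism $\pi:Y\to X$ from a normal projective variety which maps to a model of $K_0$. The generic fiber $F$ has dimension at most two. Write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)+E$, with $E\geq0$ exceptional and the coefficients of $\Delta_Y$ in $[0,1)$. By resolution of excellent surfaces, we may assume that $F$ is regular and that $\Delta_F=\Delta_Y|_F$ has simple normal crossing support.

Poles along vertical divisors can be cleared by elements of the $R_j$. So every rational function on $F$ with poles bounded by a multiple of $D+E$ lies in $K_0$. Hence $\kappa(F,K_F+\Delta_F)=0$. The minimal model and abundance theorems hold for klt surfaces over arbitrary fields \cite{tanaka1,tanaka2}. So $K_F+\Delta_F$ is $\Q$-linearly equivalent to an effective divisor which is exceptional for a birational morphism from $F$. This is also clear if $\dim F\leq1$. Therefore $h^0(F,jD+G)$ is bounded in $j$ for every $G$. By Lemma \ref{abund}, whose proof uses only normality, $D$ is abundant. Now apply Theorem \ref{main}.

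(2) By (1), we may assume that $\kappa(X,D)\leq1$. The case $\kappa=0$ is trivial. If $K_0=k(C)$ for a smooth projective curve $C$, then $R_j=\Gamma(jL)$ for a divisor $L$ on $C$. The coefficient of $L$ at a point $y$ is the minimum of $\ord_S(D)/e_S$, taken over the prime divisors $S\subset X$ with $\ord_S|_{K_0}=e_S\ord_y$ and $e_S>0$. So $L$ is an ample $\Q$-divisor, and the ring is finitely generated.
\end{proof}

\section{Appendix:~A criterion for semi-ampleness}\label{sec-app}

Here we prove the criterion used in Section \ref{sec-fg}. It is close to \cite{keel2} and \cite{ct}, and it rests on the following two results. We assume that $k$ is uncountable.

\begin{thm}[{\cite[Theorem 0.2]{keel}}]\label{keelthm}
Let $L$ be a nef line bundle on a projective $k$-scheme. Let $\mathbb E(L)$ be the union of the positive-dimensional subvarieties on which $L$ is not big; it is closed. If $L$ is semi-ample on the reduced scheme $\mathbb E(L)$, then $L$ is semi-ample.
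\end{thm}

\begin{thm}[{\cite[Theorem 1.2, Lemmas 2.13 and 2.15]{ct}}]\label{ctthm}
Let $f$ be a projective surjective morphism with connected fibers between $k$-schemes of finite type. If a line bundle is torsion on every reduced closed fiber of $f$, then a positive power of it is a pull-back from the base.
\end{thm}

\begin{lem}\label{frobdesc}
Let $f:U\to V$ be a proper surjective morphism of reduced $k$-schemes of finite type, $L$ a line bundle on $V$, and $s$ a section of $f^*L$ which is constant on each closed fiber. Then some power of $s$ descends to $V$.
\end{lem}

\begin{proof}
The image of $U$ in the total space of $L$ is proper and bijective over $V$. So it is a finite universal homeomorphism over $V$, and an iterate of Frobenius factors through it.
\end{proof}

\begin{prop}\label{criterion}
Let $L$ be a nef line bundle on a projective variety. Assume that $L$ satisfies {\em(E1)} and {\em(E2)}, and is torsion on every $L$-equivalence class. Then $L$ is semi-ample.
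\end{prop}

\begin{proof}
We show by noetherian induction that $L|_Y$ is semi-ample for every reduced closed subscheme $Y$ which is a union of classes. Let $\mathcal T$ be the set of points of the Hilbert scheme of $Y$ which correspond to classes with their reduced structure. By (E1), after a stratification and purely inseparable base changes, the classes form finitely many flat families with reduced fibers. So $\mathcal T$ is bounded and constructible. Let $T$ be its closure. Let $f:U\to T$ be the reduced universal family, with the surjection $\rho:U\to Y$. Each fiber of $f$ is connected, and $L$ is numerically trivial on it. So it maps into a single class.

Let $\partial$ be the closure of $T\setminus\mathcal T$. The classes which contain a fiber over $\partial$ form a constructible set of dimension at most $\dim\partial<\dim T$. Choose a nonempty irreducible open set $T^\circ\subset T$ which avoids this set and $\partial$. Then each point of $\rho(f^{-1}T^\circ)$ has exactly one preimage in $U$.

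By Theorem \ref{ctthm}, we may assume that $\rho^*L=f^*L_T$, with $L_T$ nef. Take a subvariety $V\subset U$ which is generically finite and surjective over the closure of $T^\circ$. A general point of $\rho(V)$ is isolated in the intersection of $\rho(V)$ with its class. By (E2), $L_T$ is big on the closure of $T^\circ$. After shrinking $T^\circ$, we may therefore assume that $T_1=T\setminus T^\circ$ contains $\mathbb E(L_T)$.

The set $Y_1=\rho(f^{-1}T_1)=Y\setminus\rho(f^{-1}T^\circ)$ is a smaller closed union of classes. So $L|_{Y_1}$ is semi-ample. By Lemma \ref{frobdesc}, every section of a power of $L|_{Y_1}$ has a power which induces a section on $T_1$. Hence $L_T|_{T_1}$ is semi-ample, and so is $L_T$ by Theorem \ref{keelthm}.

The set $T_1$ is a union of fibers of the contraction defined by $L_T$. By Lemma \ref{frobdesc} and Serre vanishing on the target of this contraction, every section of a power of $L_T|_{T_1}$ has a power which extends to $T$. Also, the sections of powers of $L_T$ which vanish on $T_1$ have no common zero in $T^\circ$. Pull back to $U$ these sections, and the extensions of the sections which come from $Y_1$. They are constant on the fibers of $\rho$. By Lemma \ref{frobdesc}, their powers descend to $Y$, where they have no common zero.
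\end{proof}

\section{Comments}\label{sec-com}

\begin{say}
Several ingredients adapt earlier ideas. The self-improving estimate in Proposition \ref{key} is modeled on Viehweg's weak positivity argument and on Patakfalvi's version of it with the trace map \cite{patakfalvi}. Our order functions are sums of two filtrations, as in the work of Xu--Zhuang \cite{xz}. Specializing jets from a general point goes back to Angehrn--Siu \cite{as}; see also \cite{ctx}. The elements $f_\alpha$ are the Frobenius roots used for test ideals in \cite{bms}. The plan of showing first that a limiting b-divisor is rational and descends to a model is Shokurov's (see \cite{corti}). Treating bigraded rings by projective bundles is a standard device (see \cite{bchm}).
\end{say}

\begin{say}
We do not prove the abundance conjecture in characteristic $p$. For the pairs considered here, Theorem \ref{main} reduces it to the equality $\kappa=\nu$, which is the role that Kawamata's theorem plays in characteristic zero. For canonical rings, the remaining case is that of a non-abundant $K_X$ with $2\leq\kappa(X)\leq\dim X-3$. The abundance conjecture predicts that this case does not occur.
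\end{say}

\begin{say}
The theorem in \cite{fujino} is stated over an arbitrary base, whereas we treat only projective varieties over a field. We also make no claim about klt pairs which are not strongly $F$-regular and are not known to have a log resolution.
\end{say}

\begin{thebibliography}{99}

\bibitem{ambro} F.~Ambro, Shokurov's boundary property, J. Differential Geom. \textbf{67} (2004).

\bibitem{as} U.~Angehrn and Y.-T.~Siu, Effective freeness and point separation for adjoint bundles, Invent. Math. \textbf{122} (1995).

\bibitem{bwx} F.~Bernasconi, J.~Witaszek, and Z.~Xu, Abundance for threefolds in characteristic $p>42$, arXiv:2610.10439.

\bibitem{birkar} C.~Birkar, Existence of flips and minimal models for $3$-folds in char $p$, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{bchm} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. \textbf{23} (2010).

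\bibitem{bw} C.~Birkar and J.~Waldron, Existence of Mori fibre spaces for $3$-folds in char $p$, Adv. Math. \textbf{313} (2017).

\bibitem{bms} M.~Blickle, M.~Musta\c t\u a, and K.~Smith, Discreteness and rationality of $F$-thresholds, Michigan Math. J. \textbf{57} (2008).

\bibitem{ct} P.~Cascini and H.~Tanaka, Relative semi-ampleness in positive characteristic, Proc. Lond. Math. Soc. \textbf{121} (2020); arXiv:1706.04845.

\bibitem{ctx} P.~Cascini, H.~Tanaka, and C.~Xu, On base point freeness in positive characteristic, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{corti} A.~Corti (ed.), {\em Flips for $3$-folds and $4$-folds}, Oxford University Press, 2007.

\bibitem{dejong} A.~J.~de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem{fujino} O.~Fujino, On Kawamata's theorem, arXiv:0910.1156.

\bibitem{fm} O.~Fujino and S.~Mori, A canonical bundle formula, J. Differential Geom. \textbf{56} (2000).

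\bibitem{gl} Y.~Gongyo and B.~Lehmann, Reduction maps and minimal model theory, Compos. Math. \textbf{149} (2013).

\bibitem{hx} C.~Hacon and C.~Xu, On the three dimensional minimal model program in positive characteristic, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{hw} N.~Hara and K.-i.~Watanabe, $F$-regular and $F$-pure rings vs. log terminal and log canonical singularities, J. Algebraic Geom. \textbf{11} (2002).

\bibitem{kawamata} Y.~Kawamata, Pluricanonical systems on minimal algebraic varieties, Invent. Math. \textbf{79} (1985).

\bibitem{keel} S.~Keel, Basepoint freeness for nef and big line bundles in positive characteristic, Ann. of Math. \textbf{149} (1999).

\bibitem{keel2} S.~Keel, Polarized pushouts over finite fields, Comm. Algebra \textbf{31} (2003).

\bibitem{lai} C.-J.~Lai, Varieties fibered by good minimal models, Math. Ann. \textbf{350} (2011).

\bibitem{lm} R.~Lazarsfeld and M.~Musta\c t\u a, Convex bodies associated to linear series, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

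\bibitem{mustata} M.~Musta\c t\u a, The non-nef locus in positive characteristic, in {\em A celebration of algebraic geometry}, Clay Math. Proc. \textbf{18} (2013).

\bibitem{openai} OpenAI, Log abundance in characteristic zero, preprint, September 2026.

\bibitem{patakfalvi} Zs.~Patakfalvi, Semi-positivity in positive characteristics, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem{ss} K.~Schwede and K.~Smith, Globally $F$-regular and log Fano varieties, Adv. Math. \textbf{224} (2010).

\bibitem{tanaka1} H.~Tanaka, Minimal model program for excellent surfaces, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{tanaka2} H.~Tanaka, Abundance theorem for surfaces over imperfect fields, Math. Z. \textbf{295} (2020).

\bibitem{waldron} J.~Waldron, Finite generation of the log canonical ring for $3$-folds in char $p$, Math. Res. Lett. \textbf{24} (2017).

\bibitem{witaszek} J.~Witaszek, On the canonical bundle formula and log abundance in positive characteristic, Math. Ann. \textbf{381} (2021).

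\bibitem{xz} C.~Xu and Z.~Zhuang, Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
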